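\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\ld}{\underline d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\supp}{supp}

\title{\bfseries The inverse problem for Kneser's theorem on lower density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
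\maketitle

\begin{abstract}
Write $\ld$ for lower asymptotic density. We determine all pairs of sets $A,B$ of non-negative integers with $\ld(A+B)\le \ld(A)+\ld(B)$. No density is assumed to exist, and no condition is placed on residue classes. This settles the case of equality in Kneser's theorem of 1953, and the special case of sets with natural density solves a problem of Erd\H os and Graham. We also show that the classification is stable, uniformly over all pairs. The main tool is a local form of Kneser's inequality in which one summand is arbitrary.
\end{abstract}

\tableofcontents

\section{Introduction}

How small can the sumset $A+B=\{a+b:a\in A,\ b\in B\}$ be, and which sets make it that small? For subsets of $\N_0=\{0,1,2,\dots\}$ the classical measure of size is the lower density
\[
\ld(A)=\liminf_{n\to\infty}\frac{|A\cap[0,n]|}{n},
\]
and the first question was answered by Kneser. We write $A_{(q)}$ for the image of $A$ in $\Z/q\Z$.

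\begin{Theorem}[Kneser's theorem in the integers, \cite{Kne53}]\label{thm:kneser}
If $A,B\subseteq\N_0$ are non-empty and $\ld(A+B)<\ld(A)+\ld(B)$, then there is $q\in\N$ such that $A+B$ contains all large elements of $A+B+q\Z$ and $|A_{(q)}+B_{(q)}|=|A_{(q)}|+|B_{(q)}|-1$.
\end{Theorem}

Apart from these periodic exceptions, the least possible value of $\ld(A+B)$ is thus $\ld(A)+\ld(B)$. The inverse problem asks when this value is attained. For Haar measure on a compact abelian group, both questions have complete answers.

\begin{Theorem}[Sumsets in compact groups, {\cite[Satz 1]{Kne56}, \cite[Theorem 1.3 and Corollary 3.1]{Gri14}}]\label{thm:compact}
Let $U,V$ be non-empty $\sigma$-compact subsets of a compact abelian group with Haar probability measure $m$.
\begin{enumerate}[label=(\roman*)]
\item If $m(U+V)<m(U)+m(V)$, then the stabilizer $H$ of $U+V$ is open and $m(U+V)=m(U+H)+m(V+H)-m(H)$.
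\item If $m(U),m(V)>0$ and $m(U+V)=m(U)+m(V)$, then one of the following holds.
\begin{itemize}
\item[(P)] $U+V$ is contained in a clopen set of the same measure.
\item[(K)] There are an open subgroup $H$, a continuous surjective homomorphism $\chi\colon H\to\T=\R/\Z$ and closed arcs $I,J$ such that $U$ and $V$ are subsets of full measure of translates of $\chi^{-1}(I)$ and $\chi^{-1}(J)$.
\item[(QP)] There are a proper open subgroup $H$ and non-empty sets $U_0=U\cap(u+H)$, $V_0=V\cap(v+H)$ with $m(U_0+V_0)=m(U_0)+m(V_0)$, such that $U\setminus U_0$ and $V\setminus V_0$ have full measure in each coset of $H$ that they meet. Modulo $H$, the element $u+v$ has only one representation in $U+V$, and $m(U+V+H)=m(U+H)+m(V+H)-m(H)$.
\end{itemize}
\end{enumerate}
\end{Theorem}

Our case (P) merges Griesmer's cases (P) and (E), by means of part (i).

In the integers, the inverse problem has been solved only under regularity assumptions. Bj\"orklund and Fish \cite[Theorem 1.18]{BF19} treat an equality case in which one summand is syndetic, the other is spread out over residue classes, and the sumset contains no piecewise periodic set. The closest result is that of Ackelsberg and Richter \cite[Theorem 1.4]{AR26}. They assume that the natural densities $d(A)>0$ and $d(B)$ exist, that $d(A)+d(B)<1$, and that $B$ meets every residue class. They show that equality then comes either from two Bohr intervals with a common irrational frequency, or from a set $A$ that is almost invariant under a translation. In \cite[Section 16.2]{AR26} they ask what happens when the densities need not exist, what happens when $B$ misses some residue classes, and whether their theorem is stable. Related work includes \cite{Bil97} on small doubling for lower density, \cite{Jin10,Gri13} on upper Banach density, and \cite{MM26} on difference sets.

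We solve the inverse problem with no assumptions. The answer is built from one operation and three basic types. In the next two definitions $A,B\subseteq\N_0$ are non-empty, $\alpha=\ld(A)$ and $\beta=\ld(B)$. The parameter $\eps\ge0$ is needed only for stability, and we omit it from the terminology when $\eps=0$.

\begin{Definition}[Reductions]\label{def:red}
An \emph{$\eps$-reduction of $(A,B)$ modulo $h$} is given by residues $x\in A_{(h)}$ and $y\in B_{(h)}$, with $0\le x,y<h$, such that
\begin{enumerate}[label=(\roman*)]
\item $|A_{(h)}+B_{(h)}|=|A_{(h)}|+|B_{(h)}|-1$, and $x+y$ has only one representation in $A_{(h)}+B_{(h)}$;
\item the sets $A^\circ=\{n:hn+x\in A\}$ and $B^\circ=\{n:hn+y\in B\}$ satisfy
\[
|A_{(h)}|-1+\ld(A^\circ)\le h\alpha+\eps,\qquad |B_{(h)}|-1+\ld(B^\circ)\le h\beta+\eps .
\]
\end{enumerate}
The pair $(A^\circ,B^\circ)$ is the \emph{core} of the reduction.
\end{Definition}

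The left sides in (ii) are always at least $h\alpha$ and $h\beta$. So for $\eps=0$, condition (ii) says that filling in the classes other than $x$ and $y$ leaves the lower densities unchanged. Every pair is its own core modulo $1$. The finite pairs in (i) are described by Kemperman's structure theorem \cite{Kem60}, and reductions are the analogue of his quasi-periodic decompositions.

\begin{Definition}[Basic types]\label{def:types}
We call $(A,B)$
\begin{enumerate}[label=(\roman*)]
\item an \emph{$\eps$-circle pair} if there is $\theta\in\T$ of order greater than $1/\eps$ (irrational, if $\eps=0$) such that $A\theta$ and $B\theta$ lie in closed arcs of lengths at most $\alpha+\eps$ and $\beta+\eps$;
\item an \emph{$\eps$-interval pair} if $0<\alpha,\beta<1$ and there are $L_j\to\infty$ with
\[
A\cap[0,L_j]\subseteq[0,(\alpha+\eps+o(1))L_j],\qquad B\cap[0,L_j]\subseteq[0,(\beta+\eps+o(1))L_j];
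\]
\item an \emph{$\eps$-null pair} if, possibly after exchanging $A$ and $B$,
\[
\liminf_{n\to\infty}\frac{|(A+B)\cap[0,n]|+|B\cap[0,n]|}{n}\le\alpha+\eps .
\]
\end{enumerate}
\end{Definition}

In a null pair there is a sequence of scales along which $A$ has density $\alpha$, $B$ has density zero, and $A+B$ agrees with every translate $A+b$, $b\in B$, up to density zero. As in compact groups, nothing further is asserted when $\alpha=\beta=0$.

\begin{Theorem}[Inverse theorem for lower density]\label{thm:main}
Non-empty sets $A,B\subseteq\N_0$ satisfy $\ld(A+B)\le\ld(A)+\ld(B)$ if and only if one of the following holds.
\begin{enumerate}[label=(\arabic*)]
\item There is $h\in\N$ with $d(A+B+h\Z)\le\ld(A)+\ld(B)$.
\item $(A,B)$ has a reduction whose core is a circle pair, an interval pair or a null pair.
\item $(A,B)$ has reductions modulo arbitrarily large integers.
\end{enumerate}
\end{Theorem}

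By Theorem~\ref{thm:kneser}, the inequality can be strict only in case (1). In that case $|A_{(h)}+B_{(h)}|\le|A_{(h)}|+|B_{(h)}|$, and such finite pairs are classified in \cite{Kem60,Gry09}. If $B$ meets every residue class, $\alpha>0$ and $\alpha+\beta<1$, then (1) fails and every reduction has $|A_{(h)}|=1$, so (3) fails too. Circle and null cores then correspond to the two cases of \cite[Theorem 1.4]{AR26}.

Erd\H os and Graham \cite[p.~51]{EG80} asked for all sets of positive density with $d(A+B)=d(A)+d(B)$. This is Problem 335 in \cite{Bloom}, and it is recorded as open in \cite[Problem 1.4]{MM26}. It is a special case of Theorem~\ref{thm:main}.

\begin{Corollary}\label{cor:EG}
If at least one of $A$ and $B$ has a natural density, then Theorem~\ref{thm:main} holds with interval pairs deleted from (2).
\end{Corollary}

The classification is stable, with constants that do not depend on the sets or on their densities.

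\begin{Theorem}[Stability]\label{thm:stable}
For every $\eps>0$ there are $\delta>0$ and $h_0\in\N$ with the following property. If $A,B\subseteq\N_0$ are non-empty and $\ld(A+B)\le\ld(A)+\ld(B)+\delta$, then for some $h\le h_0$ either $d(A+B+h\Z)\le\ld(A)+\ld(B)+\eps$, or $(A,B)$ has an $\eps$-reduction modulo $h$ whose core is an $\eps$-circle, $\eps$-interval or $\eps$-null pair. Conversely, each of these conclusions implies $\ld(A+B)\le\ld(A)+\ld(B)+5\eps$.
\end{Theorem}

The main difficulty is that lower density is not additive over residue classes. The parts of a set in different classes may be thin at different scales, so the classes cannot be studied one at a time. We handle this with the following inequality, which assumes nothing about $A$ and therefore survives cutting $A$ into pieces. For $h\in\N$ put
\begin{equation}\label{eq:lambda}
\lambda_h(B)=\min\Big\{\ld(B),\ \inf_q\frac{|B_{(q)}|-1}{q}\Big\},
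\end{equation}
where $q$ ranges over the integers $q\nmid h$ for which $B+q\Z$ has least period $q$. Note that $\lambda_{j!}(B)\ge\ld(B)-1/j$.

\begin{Theorem}[Local form of Kneser's inequality]\label{thm:local}
Let $B\subseteq\N_0$ be non-empty, $h\in\N$ and $\eps>0$. There is $M$ such that for every $A\subseteq\Z$, every $a\in A$ and every integer $c\ge a$ with $c\notin A+B$ and $c-a\in B+h\Z$,
\[
|(A+B)\cap[a,c]|\ \ge\ |A\cap[a,c]|+(\lambda_h(B)-\eps)(c-a)-M .
\]
\end{Theorem}

For Schnirelmann-type densities, an inequality of this shape is due to Mann \cite{Man51}. There the density hypothesis includes the initial segment of $B$, and no congruence condition appears.

\section{Notation}

We write $\Zh$ for the profinite completion of $\Z$, and $m$ for the Haar probability measure of any compact group. Periodic subsets of $\Z$ are identified with clopen subsets of $\Zh$. A set is \emph{$h$-periodic} if it is a union of classes modulo $h$. Upper Banach density is denoted by $d^*$, and $\|\cdot\|$ is the distance to the nearest integer.

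If the stabilizer $H$ of $U+V$ is open, then Theorem~\ref{thm:compact}(i), applied to $U+H$ and $V+H$, gives
\begin{equation}\label{eq:kn}
m(U+V)\ge m(U+H)+m(V+H)-m(H).
\end{equation}

We fix a non-principal ultrafilter on $\N$. All limits and $o(\cdot)$ terms in the index $s$ are taken along it, and ``for most $s$'' means for all $s$ in a member of it.

\section{Outline of the proof}\label{sec:outline}

We prove Theorems~\ref{thm:main} and~\ref{thm:stable} together by working with sequences $A=(A_s)$ and $B=(B_s)$ of non-empty subsets of $\N_0$. Constant sequences suffice for Theorem~\ref{thm:main}.

For non-empty $E\subseteq\N_0$ and $j\in\N$, let $n_j(E)$ be the least positive integer such that
\begin{itemize}
\item $E\cap[0,n_j(E)]$ meets every class modulo $j!$ that $E$ meets;
\item $|E\cap[0,n]|\ge(\ld(E)-1/j)n$ for all $n\ge n_j(E)$;
\item Theorem~\ref{thm:local} holds for $B=E$, all $h\le j$ and $\eps=1/j$, with $M=n_j(E)$.
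\end{itemize}
A \emph{section modulo $h$} of $E$ is a non-empty set $\{n:hn+x\in E\}$ with $0\le x<h$. A scale $N_s\to\infty$ is \emph{admissible} if $n_j(E_s)=o(N_s)$ whenever $j,h$ are fixed and $E_s$ is a section modulo $h$ of $A_s$ or $B_s$. For constant sequences every scale is admissible.

A \emph{limit pair} consists of $A$, $B$ and an admissible scale. Operations on sequences of sets are performed termwise. We put
\[
C=A+B,\qquad \alpha=\lim\ld(A_s),\qquad \beta=\lim\ld(B_s),\qquad\gamma=\alpha+\beta .
\]
For a sequence of sets $E=(E_s)$ and $t\in[0,1]$, let
\[
E(t)=\lim\frac{|E_s\cap[0,tN_s]|}{N_s},\qquad \mu(E)=E(1).
\]
The function $E(t)$ is Lipschitz, and we denote its derivative by $\dot E$. By admissibility, $A(t)\ge\alpha t$ and $B(t)\ge\beta t$. The limit pair is \emph{tight} if $\mu(C)\le\gamma$. We say that $E$ \emph{fills} a periodic set $P$ if $\mu(P\setminus E)=0$.

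An \emph{element of $E$ at time $t$} is a sequence $n_s\in E_s\cap[0,N_s]$, defined for most $s$, with $n_s/N_s\to t$. By a diagonal argument, the times of elements of $E$ form a closed set. A \emph{gap} is an element of the complement of $C$. Let $\overline E\subseteq\Zh$ be the compact set whose image modulo each $q$ equals $(E_s)_{(q)}$ for most $s$, and put
\[
X=\overline A,\qquad Y=\overline B .
\]
Then $m(X)\ge\alpha$ and $m(Y)\ge\beta$. Every residue class that meets $X$ contains an element of $A$ at time $0$, and likewise for $Y$ and $B$.

The limit pair \emph{reduces modulo $q$} if $\mu(A)=\alpha$, $\mu(B)=\beta$, the sets $X_{(q)},Y_{(q)}$ satisfy Definition~\ref{def:red}(i) for some $x,y$, and $A$ and $B$ fill all classes of $X_{(q)}\setminus\{x\}$ and $Y_{(q)}\setminus\{y\}$ respectively. The cores then form a limit pair at scale $N_s/q$, with
\begin{equation}\label{eq:core}
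\lim\ld(A^\circ_s)=q\alpha-|X_{(q)}|+1,\qquad \lim\ld(B^\circ_s)=q\beta-|Y_{(q)}|+1 .
\end{equation}
Indeed, ``$\ge$'' always holds, and the right sides equal $\mu(A^\circ)$ and $\mu(B^\circ)$. Since $C$ fills every class of $X_{(q)}+Y_{(q)}$ other than $x+y$, the core of a tight pair is tight.

\begin{Theorem}\label{thm:step}
Every tight limit pair satisfies one of the following.
\begin{enumerate}[label=(\alph*)]
\item $X+Y$ is contained in a periodic set of density at most $\gamma$.
\item $\mu(A)=0$ or $\mu(B)=0$.
\item The pair reduces modulo some $q\ge2$.
\item $\alpha,\beta>0$, $\gamma<1$, and there are closed arcs $I,J$ of lengths $\alpha,\beta$ and $\theta_s\in\T$, with $N_s\|q\theta_s\|\to\infty$ for every $q\in\N$, such that $\lim a_s\theta_s\in I$ and $\lim b_s\theta_s\in J$ for all elements $(a_s)$ of $A$ and $(b_s)$ of $B$ at time $0$.
\item $\alpha,\beta>0$, $\gamma<1$, and there is $\ell\in(0,1]$ such that $A$ has no element at a time in $(\alpha\ell,\ell)$ and $B$ has no element at a time in $(\beta\ell,\ell)$.
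\end{enumerate}
\end{Theorem}

Nearly rational frequencies in (d) lead back to (e).

\begin{Lemma}\label{lem:rational}
Suppose (d) holds with $\theta_s=p/q\pm1/L_s$, where $p/q$ is fixed and $(L_s)$ is an admissible scale. Then (e) holds at scale $(L_s)$ with $\ell=1$.
\end{Lemma}

\begin{proof}
We may assume that the sign is $+$ and that $p/q$ is in lowest terms. Since $L_s=o(N_s)$, the inclusions in (d) apply to all elements up to $L_s$. In each class modulo $q$, the points $n\theta_s$ with $n\le L_s$ equidistribute in $\T$. So on $[0,L_s]$ the set $A_s$ has relative density at most $\alpha+o(1)$ in each class, and density at least $\alpha-o(1)$ overall. It therefore meets every class, and by admissibility it does so at elements of size $o(L_s)$. Hence $I\supseteq\frac1q\Z/\Z$, and the same holds for $J$. As $\gamma<1$, this forces $q=1$.

Now $I=[-v,\alpha-v]$ with $0\le v\le\alpha$, and $m(I\cap[0,u])\ge\alpha u$ for all $u\le1$. Taking $u=1-v$ gives $v=0$. In the same way $J=[0,\beta]$.
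\end{proof}

We now deduce the main results. Starting from a tight limit pair, apply Theorem~\ref{thm:step}, pass to the core whenever (c) holds, and repeat. A reduction modulo $q$ followed by a reduction of the core modulo $q'$ is a reduction modulo $qq'$. By \eqref{eq:core}, if a core satisfies (a) then so does the original pair. So there are three outcomes:
\begin{enumerate}[label=(\Roman*)]
\item the original pair satisfies (a);
\item the original pair, or its core modulo some $h$, satisfies (b), (d) or (e);
\item the original pair reduces modulo arbitrarily large $h$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:EG}]
A pair of any of the three $\eps$-types clearly satisfies $\ld(A+B)\le\alpha+\beta+3\eps$. For an $\eps$-reduction we have
\[
h\,\ld(A+B)\le|A_{(h)}|+|B_{(h)}|-2+\ld(A^\circ+B^\circ)
\le h(\alpha+\beta)+2\eps+\ld(A^\circ+B^\circ)-\ld(A^\circ)-\ld(B^\circ).
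\]
This proves that (2) and (3) are sufficient, and (1) obviously is. It also proves the last sentence of Theorem~\ref{thm:stable}.

For necessity, take constant sequences and a scale along which $A+B$ has density $\ld(A+B)$. By \eqref{eq:core}, reductions of this limit pair are reductions of $(A,B)$. Outcomes (I) and (III) give (1) and (3). In outcome (II), case (b) gives a null core and (e) an interval core. Case (d) gives a circle core if $\lim\theta_s$ is irrational, and an interval core otherwise, by Lemma~\ref{lem:rational}.

Finally, suppose the core is an interval pair, and let $\alpha^\circ=\ld(A^\circ)\in(0,1)$. The density of $A$ in $[\alpha^\circ hL_j,hL_j]$ is at most $(|A_{(h)}|-1)/h+o(1)=\alpha-\alpha^\circ/h+o(1)$. So $A$ has no natural density, and neither has $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Suppose that for each $s$ the pair $(A_s,B_s)$ is a counterexample with $\delta=1/s$ and $h_0=s$. Choose $R_s$ with $R_s\ge s\,n_s(E)$ for every section $E$ of $A_s$ or $B_s$ to a modulus at most $s$. Every scale that is at least $R_s$ is then admissible for the pair and for its cores.

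There are finitely many cores $(E,F)$ of $\eps$-reductions of $(A_s,B_s)$ to moduli at most $s$, and none has any of the three $\eps$-types. So we may enlarge $R_s$, and then choose $M_s\ge R_s$, so that each of them has the following properties.
\begin{itemize}
\item No $n\ge R_s$ satisfies $|(E+F)\cap[0,n]|+|F\cap[0,n]|\le(\ld(E)+\eps)n$, or the same with $E,F$ exchanged.
\item If $0<\ld(E),\ld(F)<1$, no $L\ge R_s/2$ satisfies both $E\cap[0,L]\subseteq[0,(\ld(E)+\eps)L]$ and $F\cap[0,L]\subseteq[0,(\ld(F)+\eps)L]$.
\item If $\|q\theta\|\ge1/R_s$ for all $q\le1/\eps$, then $(E\cap[0,M_s])\theta$ and $(F\cap[0,M_s])\theta$ do not both lie in closed arcs of lengths at most $\ld(E)+\eps$ and $\ld(F)+\eps$.
\end{itemize}
The last choice is possible because the frequencies and arcs in question form a compact set. Choose $N_s\ge s^2M_s$ with $|(A_s+B_s)\cap[0,N_s]|\le(\ld(A_s+B_s)+1/s)N_s$. This defines a tight limit pair.

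In outcomes (I) and (III) there is a fixed $h$ with $\lim d(A_s+B_s+h\Z)<\gamma+\eps$, a contradiction. In outcome (II), by \eqref{eq:core}, we have the core of an $\eps$-reduction for most $s$. Case (b) contradicts the first property and (e) the second. In case (d), the third property shows that $\|q\theta_s\|<1/R_s$ for some fixed $q\le1/\eps$ and most $s$. Then $\theta_s=p/q\pm1/L_s$ with $L_s\ge R_s$, and Lemma~\ref{lem:rational} contradicts the second property.
\end{proof}

\paragraph{Outline of the proof of Theorem~\ref{thm:step}.}
We prove Theorem~\ref{thm:local} in Section~\ref{sec:local}. In Section~\ref{sec:model} we model a limit pair by functions on $[0,1]\times K$, with $K$ a compact group, and in Section~\ref{sec:degenerate} we treat two degenerate cases. In the remaining case, Theorem~\ref{thm:local} says that $A$ minimizes $\mu(E+B)-\mu(E)$ in a large family of sets $E$. In Section~\ref{sec:obstructions} we compare $A$ with its unions and intersections with periodic sets, in the manner of Hamidoune's isoperimetric method \cite{Ham96}. This either produces a reduction or removes all congruence obstructions.

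After that there are two possibilities. If $A$, $B$ and the gaps all occur at the same times, we apply Theorem~\ref{thm:compact} in $K$ and obtain (d); this is Section~\ref{sec:mixed}. Studying a sumset locally through an inverse theorem in a compact group is also the strategy of \cite{AR26}. Otherwise a real-variable argument gives (e); this is Section~\ref{sec:finish}.

\section{A local form of Kneser's inequality}\label{sec:local}

The following lemma is a variant of results in \cite{Jin10,Gri13,BF19}. We derive it from Theorem~\ref{thm:kneser}.

\begin{Lemma}\label{lem:ergodic}
Let $(\Omega,\nu,T)$ be an invertible ergodic system, $E\subseteq\Omega$ measurable, and $B\subseteq\N_0$ non-empty. For almost every $\omega$, the set $A_\omega=\{n\in\Z:T^n\omega\in E\}$ satisfies $d(A_\omega+B)\ge d(A_\omega)+d^*(B)$, or else $A_\omega+B$ is periodic.
\end{Lemma}

\begin{proof}
Write $F+E=\bigcup_{n\in F}T^nE$, so that $d(A_\omega+F)=\nu(F+E)$ almost surely. If $\nu(E)=0$ then $A_\omega$ is almost surely empty. So assume that $\nu(E)>0$ and $\nu(B+E)<\nu(E)+d^*(B)$.

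By Furstenberg's correspondence principle there is $B'\subseteq\N_0$ with $d(B')=d^*(B)$ such that each finite subset of $B'$ has a translate in $B$. Then $\nu(B'+E)\le\nu(B+E)$. For typical $\omega$, Theorem~\ref{thm:kneser} applies to $A_\omega\cap\N_0$ and $B'$, and gives a modulus $q$. By recurrence, $A_\omega$ and $A_\omega\cap\N_0$ have the same image $S$ modulo $q$. The periodic set $P=A_\omega+B'+q\Z$ thus has density $\nu(B'+E)=(|S|+|B'_{(q)}|-1)/q$.

Exhaust $B'$ by finite sets and translate them into $B$. Along a subsequence the translations are congruent to a fixed $t$ modulo $q$, so $A_\omega+B$ contains $P+t$ up to density zero. The set $A_\omega$ has density at least $\nu(E)-(|S|-1)/q$ in each class of $S$. If $A_\omega+B$ had an element outside $P+t$, its density would therefore be at least $\nu(E)+|B'_{(q)}|/q\ge\nu(E)+d^*(B)$, which is false. So $B+E$ is $T^q$-invariant up to a null set, and almost every orbit avoids that null set.
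\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Put $C=A+B$, $\tilde B=B+h\Z$ and $\lambda=\lambda_h(B)$.

\emph{Step 1. Blocks.} Let $a_1=a$. Given $a_i\in A\cap(c-\tilde B)$ with $a_i\le c$, let $c_i$ be the least element of $(a_i+\tilde B)\setminus C$ that is at least $a_i$. Then $c_i\le c$. Let $a_{i+1}$ be the least element of $A\cap(c-\tilde B)$ in $(c_i,c]$; if there is none, put $a_{i+1}=c+1$ and stop. This cuts $[a,c]$ into \emph{blocks} $[a_i,a_{i+1})$, each with a \emph{head} $[a_i,c_i]$ and a \emph{tail} $(c_i,a_{i+1})$.

Let $W$ be the set that agrees with $c_i-B$ on the $i$th head and with $a_i+B$ on the $i$th tail. Then
\begin{equation}\label{eq:W}
|W\cap[a_i,a_{i+1})|=|B\cap[0,a_{i+1}-a_i)| .
\end{equation}
On a head, $W$ is disjoint from $A$, and $C$ contains every point of $a_i+\tilde B$ except $c_i$. On a tail, $W\subseteq C$, and $A$ misses $c-\tilde B$.

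\emph{Step 2. Passing to a limit.} Suppose there is a counterexample for each $M\in\N$. Then the lengths $c-a$ tend to infinity. Label each $n$ in the $i$th block by its membership in $A$, $C$, $W$, the head, $\{a_i\}$ and $\{c_i\}$, and by the elements $n-a_i$, $n-c_i$, $n-c$ of $\Zh$. Let $\rho$ be a weak limit point of the empirical measures of these label sequences under the shift. A typical point $\omega$ of $\rho$ determines sets $A_\omega,C_\omega,W_\omega\subseteq\Z$ that have densities and satisfy $A_\omega+B\subseteq C_\omega$. With $\Delta(\omega)=d(C_\omega)-d(A_\omega)$ we have
\begin{equation}\label{eq:contra}
\int\Delta\,d\rho\le\lambda-\eps .
\end{equation}

Let $U_R$ be the clopen event that the block containing $0$ is longer than $R$, and let $U=\bigcap_RU_R$. By recurrence, almost every $\omega\in U$ consists of a single head or a single tail, infinite in both directions, and almost every $\omega\notin U$ contains a complete block. In particular $U$ is invariant up to a null set. By \eqref{eq:W}, $\rho(U_R\cap\{0\in W_\omega\})\ge(\ld(B)-o_{R\to\infty}(1))\rho(U_R)$. Hence $\int_Ud(W_\omega)\,d\rho\ge\lambda\rho(U)$. To contradict \eqref{eq:contra} it now suffices to show that, almost surely,
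\[
\Delta(\omega)\ge\lambda\ \text{ off }U,\qquad \Delta(\omega)\ge w:=d(W_\omega)\ \text{ on }U .
\]

\emph{Step 3. The pointwise bounds.} On $U$ we have $w\le d^*(B)$. By Lemma~\ref{lem:ergodic}, applied to the ergodic components of $\rho$, we may therefore assume that $P=A_\omega+B$ is periodic, possibly empty. Let $q$ be its least period and put $k=(|B_{(q)}|-1)/q$. Then $B+q\Z$ also has least period $q$, and \eqref{eq:kn} gives
\begin{equation}\label{eq:Pk}
d(P)\ge d(A_\omega+q\Z)+k .
\end{equation}
If $\omega\notin U$, some $c_i$ lies in $P+h\Z$ but not in $P$. So $q\nmid h$ and $\Delta(\omega)\ge k\ge\lambda$.

Let $\omega\in U$. The labels determine integers $a',c',c''$ that represent the positions of $a_i,c_i,c$ modulo $hq$. Both $c'$ and $c''$ lie in $a'+\tilde B$. Modulo $q$, the set $W_\omega$ lies in $c'-B_{(q)}$ in the case of a head, and in $a'+B_{(q)}$ in the case of a tail. So it has density at least $w-k$ in each of these classes. By \eqref{eq:Pk}, it suffices to show that $C_\omega\setminus P$ or $(A_\omega+q\Z)\setminus A_\omega$ has density at least $w-k$.

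In a tail, $P$ misses $c''+h\Z$, which meets $a'+B$. So $P$ misses a class of $a'+B_{(q)}$, and we use $W_\omega\subseteq C_\omega$.

In a head with $c'\in P$, some class of $c'-B_{(q)}$ lies in $A_\omega+q\Z$, and we use $W_\omega\cap A_\omega=\emptyset$.

In a head with $c'\notin P$, note that $W_\omega\subseteq c'-\tilde B$. So $\tilde B$ has density at least $w-k$ in $b+q\Z$ for each $b\in B$. Choose $b\equiv c'-a'\pmod h$. As $\tilde B$ is $h$-periodic, it has the same density in $c'-a'+q\Z$. Thus $C_\omega\supseteq a'+\tilde B$ has density at least $w-k$ in $c'+q\Z$, which is disjoint from $P$.
\end{proof}

For a limit pair, define $\lambda_h(Y)$ by \eqref{eq:lambda} with $Y$ and $\beta$ in place of $B$ and $\ld(B)$, and define $\lambda_h(X)$ likewise. A modulus $q$ contributes at least $\ld(B_s)-1/q$ to \eqref{eq:lambda}, so $\lambda_h(B_s)\to\lambda_h(Y)$. Admissibility now gives the following.

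\begin{Corollary}\label{cor:local}
Suppose that $E$ has an element $(a_s)$ at time $u$, that the complement of $E+B$ has an element $(c_s)$ at time $v\ge u$, and that $c_s-a_s\in Y+h\Zh$. Then
\[
(E+B)(v)-(E+B)(u)\ge E(v)-E(u)+\lambda_h(Y)(v-u).
\]
\end{Corollary}

We also need the corresponding fact in $\Zh$.

\begin{Lemma}\label{lem:frag}
If $S\subseteq\Zh$ is compact and $S+Y$ is not $h$-periodic, then $m(S+Y)\ge m(S)+\lambda_h(Y)$. If equality holds and $\lambda_h(Y)<\beta$, then $S$ is $q$-periodic for some $q$ that attains the infimum defining $\lambda_h(Y)$.
\end{Lemma}

\begin{proof}
We may assume that $m(S+Y)<m(S)+\beta$. By Theorem~\ref{thm:compact}(i), $S+Y$ has a least period $q\nmid h$, and $m(S+Y)=m(S+q\Zh)+(|Y_{(q)}|-1)/q$. The least period of $Y+q\Zh$ is also $q$. Both claims follow.
\end{proof}

\section{A compact model}\label{sec:model}

The next construction is a Fourier-analytic limit of a standard kind; compare \cite{Sze18}. We call the first coordinate of a point of $\R\times K$ its time. Relations between functions hold almost everywhere on the set where both sides are defined.

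\begin{Proposition}\label{prop:model}
For every limit pair there are a compact metrizable abelian group $K$, a continuous surjective homomorphism $\pi\colon K\to\Zh$, measurable functions $f_A,f_B,f_C\colon[0,1]\times K\to[0,1]$ and compact sets $A^+\subseteq A^0$, $B^+\subseteq B^0$ in $K$ such that the following statements hold, also with $A$ and $B$ exchanged.
\begin{enumerate}[label=(M\arabic*)]
\item Every open subgroup of $K$ is a preimage under $\pi$. For $E\in\{A,B,C\}$ and periodic $P$, the integral of $f_E$ over $[0,t]\times\pi^{-1}(P)$ is $(E\cap P)(t)$.
\item $\pi(B^0)=Y$, and $f_C(\cdot+p)\ge f_A$ for every $p\in\supp f_B\cup(\{0\}\times B^0)$.
\item $f_A(p)f_B(p')(1-f_C(p+p'))=0$ for almost every $(p,p')$.
\item $m(B^+)\ge\beta$, and $f_C(\cdot+p)=1$ on $\{f_A>0\}$ for every $p\in\{0\}\times B^+$.
\item For every surjective character $\chi\colon K\to\T$ there are $\theta_s$, with $N_s\|q\theta_s\|\to\infty$ for all $q\in\N$, such that $\lim a_s\theta_s\in\chi(A^0)$ and $\lim b_s\theta_s\in\chi(B^0)$ for all elements of $A$ and $B$ at time $0$.
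\end{enumerate}
\end{Proposition}

\begin{proof}
Fix $i\in\N$. By repeatedly subtracting the projection onto an exponential, write $1_{A_s}$ on $[0,N_s]$ as a combination of at most $i^2$ exponentials $e^{2\pi\sqrt{-1}n\theta}$, with coefficients of modulus at most $1$, plus a remainder whose normalized Fourier transform is bounded by $1/i$. List the frequencies for all $i$, together with the constant frequencies $1/q$ for $q\in\N$, as a vector $\vartheta_s\in\T^\N$.

Let $\Lambda$ be the group of finitely supported integer vectors $w$ with $\lim N_s\|w\cdot\vartheta_s\|<\infty$. Using the representative of $w\cdot\vartheta_s$ nearest to $0$, the map $w\mapsto\lim N_s(w\cdot\vartheta_s)$ is a homomorphism $\Lambda\to\R$. Since $\R$ is divisible, it has the form $w\mapsto w\cdot\xi$ with $\xi\in\R^\N$. Put $\vartheta_s'=\vartheta_s-\xi/N_s$. The coordinates $1/q$ are unchanged, and $N_s\|w\cdot\vartheta'_s\|$ tends to $0$ for $w\in\Lambda$ and to $\infty$ otherwise.

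Let $K\le\T^\N$ be the annihilator of $\Lambda$, and let $\pi$ be given by the coordinates $1/q$. By Weyl's criterion, the points $\psi_s(n)=(n/N_s,n\vartheta_s')$ with $0\le n\le N_s$ equidistribute in $[0,1]\times K$. Let $f_E$ be the density of the limit of the measures $N_s^{-1}\sum_{n\in E_s\cap[0,N_s]}\delta_{\psi_s(n)}$. If a character $w$ has finite order on $K$, then $w\cdot\vartheta'_s=p/q+o(1/N_s)$ for a fixed rational $p/q$, so it factors through $\pi$. This gives (M1).

Let $\mathcal B$ be the set of points $\lim\psi_s(b_s)$ for elements $(b_s)$ of $B$. It is a closed subset of $[0,1]\times K$ containing $\supp f_B$. Let $B^0$ and $B^+$ be the fibres at time $0$ of $\mathcal B$ and of $\supp f_B$. Then (M2) follows from admissibility and $A_s+b_s\subseteq C_s$, and (M5) holds with $\theta_s=w\cdot\vartheta'_s$, where $w$ represents $\chi$.

For (M3), consider the number of triples $a+b=c\le N_s$ with $a\in A_s$, $b\in B_s$ and $c\notin C_s$, divided by $N_s^2$. It is zero. By Parseval's identity, replacing $1_{A_s}$ by its $i$th combination of exponentials changes it by at most $1/i+o(1)$. That combination equals $g_i(\psi_s(n))+o(1)$, uniformly in $n$, for a fixed continuous function $g_i$. Extend all functions by zero outside the times $[0,1]$. Weak convergence gives
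\[
\Big|\iint g_i(p''-p')f_B(p')(1-f_C(p''))\,dp'\,dp''\Big|\le1/i,
\]
where $p',p''$ range over $[0,1]\times K$. The Fourier transform of $f_A-g_i$ on $\R\times K$ is bounded by $1/i$. By Plancherel's theorem, the same integral with $f_A$ in place of $g_i$ is at most $2/i$. This proves (M3).

The function $p'\mapsto\int f_A(p)(1-f_C(p+p'))\,dp$ is continuous, so by (M3) it vanishes on $\supp f_B$. If $O\supseteq B^+$ is open, then the fibres of $\supp f_B$ at small times lie in $O$, and $B(t)\ge\beta t$ gives $m(O)\ge\beta$. This proves (M4).
\end{proof}

From now on we identify a periodic set with its preimage in $K$. We use two standard facts.

\begin{Lemma}\label{lem:standard}
\begin{enumerate}[label=(\roman*)]
\item Sets $U,V$ of positive measure in a compact metrizable abelian group have $\sigma$-compact subsets $U',V'$ of full measure such that $1_U*1_V>0$ on $U'+V'$, and every open set that meets $U'$ meets it in positive measure.
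\item Let $f$ be a bounded measurable function on $J\times K$, where $J$ is an open interval. If $f(\cdot+g-g')=f$ for all $g,g'$ in a subset of $\R\times K$ of positive measure, then $f$ is independent of time and invariant under an open subgroup of $K$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (i), choose symmetric neighbourhoods of $0$ along which the local averages of $1_U$ and $1_V$ converge to $1_U$ and $1_V$ almost everywhere, and keep only density points. For (ii), the differences $g-g'$ cover a neighbourhood of $0$, by Steinhaus's theorem.
\end{proof}

\section{Two degenerate cases}\label{sec:degenerate}

Fix a tight limit pair. The labels (a)--(e) refer to Theorem~\ref{thm:step}.

\begin{Lemma}\label{lem:zero}
If $\beta=0$, then (a) or (b) holds.
\end{Lemma}

\begin{proof}
Assume that $\mu(B)>0$, and choose $u$ with $0<B(u)<B(1)$. Since $C(t)\ge A(t)\ge\alpha t$ and $C(1)\le\alpha$, we have $C(1)-C(t)\le\alpha(1-t)\le A(1-t)$. So the inequality $f_C(\cdot+p)\ge f_A$ in (M2) is always an equality.

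Apply this to the points $p\in\supp f_B$ of time less than $u$, and restrict $f_C$ to the times $(u,1)$. By (M3) it takes only the values $0$ and $1$. By Lemma~\ref{lem:standard}(ii) it is the indicator function of a periodic set $P$, with $m(P)\le\alpha$. On some interval of times, $f_A$ is then the indicator function of a translate $P'$ of $P$. On that interval $f_C=1_{P'+y}$ for every $y\in Y$, so $Y-Y$ stabilizes $P$.

Modulo the period of $P$, some class $y$ of $Y$ contains positive measure of $B$ after time $u$. Adding elements of $A$ at time $0$ shows that $X+y\subseteq P$. Hence $X+Y\subseteq P$.
\end{proof}

\begin{Lemma}\label{lem:closures}
If $\alpha,\beta>0$ and $m(X)+m(Y)\le\gamma$, then (a) or (c) holds.
\end{Lemma}

\begin{proof}
Here $\mu(A)=m(X)=\alpha$ and $\mu(B)=m(Y)=\beta$, so $f_A=1_X\circ\pi$ and $f_B=1_Y\circ\pi$. By (M2), $f_C=1$ over $x+Y$ and over $X+y$ for all $x\in X$ and $y\in Y$. Integrating over $x$ shows that $f_C=1$ over $\{1_X*1_Y>0\}$.

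Take $X',Y'$ from Lemma~\ref{lem:standard}(i), and add countable dense subsets of $X$ and $Y$ to obtain $U$ and $V$. Then $m(U+V)\le\mu(C)\le m(U)+m(V)$, and $U+V$ is dense in $X+Y$. Apply Theorem~\ref{thm:compact}. Part (i) and case (P) give (a), case (K) is impossible in $\Zh$, and case (QP) gives (c).
\end{proof}

For the rest of the proof of Theorem~\ref{thm:step} we assume that $\alpha,\beta>0$ and that (a) and (c) both fail. By Lemma~\ref{lem:closures} and Theorem~\ref{thm:compact}(i),
\begin{equation}\label{eq:standing}
m(X)+m(Y)>\gamma\qquad\text{and}\qquad 1\ge m(X+Y)>\gamma .
\end{equation}
These assumptions are symmetric in $A$ and $B$.

\section{Removing congruence obstructions}\label{sec:obstructions}

\subsection{A minimizing property}

Let $\mathcal E$ be the family of non-empty sets $A\cap P$ and $A\cup(P\cap\N_0)$ with $P$ periodic; we write the latter as $A\cup P$. Put $\partial(E)=\mu(E+B)-\mu(E)$.

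\begin{Lemma}\label{lem:tau}
For $E\in\mathcal E$ and $t\in[0,1]$ there is $\tau\in[0,t]$ with
\[
(E+B)(t)\ge E(\tau)+\beta\tau+m(\overline E+Y)(t-\tau).
\]
\end{Lemma}

\begin{proof}
Let $\tau_j$ be the time of the last integer in $[0,tN_s]$ that lies in $\overline E+Y+j!\Zh$ but not in $E_s+B_s$, with $\tau_j=0$ if there is none. Corollary~\ref{cor:local}, with a suitable element of $E$ at time $0$, gives $(E+B)(\tau_j)\ge E(\tau_j)+\lambda_{j!}(Y)\tau_j$. Between the times $\tau_j$ and $t$, the density of $E+B$ is at least $m(\overline E+Y)$. The sequence $\tau_j$ is non-increasing; let $\tau$ be its limit.
\end{proof}

With $E=A$ we get $C(t)\ge\gamma t$. So $\mu(C)=\gamma$ and $C(1)-C(t)\le\gamma(1-t)$. By \eqref{eq:standing}, every periodic set containing $X+Y$ therefore contains a positive measure of gaps after each time $t<1$. By compactness there is a point $z\in X+Y$ such that
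\begin{equation}\label{eq:z}
\text{every residue class containing $z$ has a positive measure of gaps after each time }t<1 .
\end{equation}
Apply Corollary~\ref{cor:local} with these gaps and $h=j!$, and let $j\to\infty$. For $E\in\mathcal E$ we obtain
\begin{equation}\label{eq:min}
\partial(E)\ge\beta\quad\text{if $z\in\overline E+Y$ and $E+B\subseteq C$ within some residue class containing $z$.}
\end{equation}
In particular $\mu(A)=\alpha$ and $\partial(A)=\beta$, and by symmetry $\mu(B)=\beta$.

The gaps have measure $1-\gamma>0$. So there is a largest $h\ge1$ such that all gaps, apart from a set of $\mu$-measure zero, lie in a single class $Z$ modulo $h$. We fix $h$ and $Z$ for the rest of the proof. By \eqref{eq:z}, $z\in Z$. Define the $h$-periodic sets
\[
R_A=\Zh\setminus(Z-Y),\qquad R_B=\Zh\setminus(Z-X).
\]
The set $(A\cup R_A)+B$ has measure $\gamma$, so \eqref{eq:min} shows that $A$ fills $R_A$. Likewise $B$ fills $R_B$. Let $r\ge1$ be the number of representations of $Z$ in $X_{(h)}+Y_{(h)}$. Counting classes modulo $h$ gives
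\begin{equation}\label{eq:r}
m(R_A)+m(R_B)=1-r/h .
\end{equation}
If $r=1$ then the pair reduces modulo $h$. Since (c) fails, \emph{either $h=1$ or $r\ge2$.}

\subsection{The sharp constant}

\begin{Proposition}\label{prop:unobstructed}
We have $\lambda_h(X)=\alpha$ and $\lambda_h(Y)=\beta$.
\end{Proposition}

\begin{proof}
Suppose not. By symmetry we may assume that $\kappa:=\lambda_h(Y)<\beta$, and that $\kappa\le\lambda_h(X)$ in case $\lambda_h(X)<\alpha$. Finitely many moduli attain the infimum $\kappa$. Let $q$ be the largest, and put $H=q\Zh$ and $D=z-Y+H$. Then $q\nmid h$ and
\begin{equation}\label{eq:YH}
m(D)=m(Y+H)=\kappa+1/q<\beta+1/q .
\end{equation}

\emph{Case 1. The set $X'=X\setminus D$ is not contained in $R_A$.}
Let $A'=A\setminus D$ and $P=X'+Y$. The set $P$ meets $Z$ and misses $z+H$, so it is not $h$-periodic.

We have $(A\cup D^c)+B\subseteq C\cup(z+H)^c$. So \eqref{eq:min} and \eqref{eq:YH} give $\mu(C\cap(z+H))-\mu(A\cap D)\ge\beta-\kappa$. Subtract this from $\partial(A)=\beta$, and use Lemmas~\ref{lem:tau} and~\ref{lem:frag}:
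\[
\kappa\ge\mu(C\setminus(z+H))-\mu(A')\ge\partial(A')\ge\beta\tau+(1-\tau)(m(P)-m(X'))\ge\beta\tau+(1-\tau)\kappa .
\]
Hence $\tau=0$ and $m(P)=m(X')+\kappa$. By Lemma~\ref{lem:frag}, $X'$ is invariant under $H'=q'\Zh$, where $q'$ also attains $\kappa$. Moreover $A$ fills $X'$, and $C\setminus(z+H)$ agrees with $P$ up to measure zero.

We claim that $H\subseteq H'$. The set $X'$ misses $z-Y+H+H'$ but meets $z-Y+h\Zh$. So no set between $Y$ and $Y+H+H'$ is $h$-periodic, and Lemma~\ref{lem:frag} applies to $H\cap H'$ and to $H\cup H'$. Since
\[
m(Y+(H\cap H'))+m(Y+(H\cup H'))\le m(Y+H)+m(Y+H')=m(H)+m(H')+2\kappa,
\]
equality holds in that lemma for $H\cap H'$. So $H\cap H'$ has a period at most $q$, which proves the claim. Thus $X'$ and $P$ are $q$-periodic.

By \eqref{eq:YH}, $B$ has positive measure in every class of $Y_{(q)}$. So $C$ has positive measure in every class of $X_{(q)}+Y_{(q)}$, and therefore
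\[
X+Y+H=P\cup(z+H),\qquad m(X+Y+H)=m(X')+\kappa+1/q .
\]

Suppose that $X\cap D$ lies in a single class $x$ modulo $q$, and let $y$ be the class $z-x$. Then Definition~\ref{def:red}(i) holds, and $A$ fills its classes other than $x$. Enlarging $B$ by its classes other than $y$ adds only elements of $P$ to $C$. So the version of \eqref{eq:min} with $A,B$ exchanged shows that $B$ fills these classes. The pair reduces modulo $q$, a contradiction.

Otherwise $m(X+Y+H)<m(X+H)+\kappa$, so $X+Y+H$ is $h$-periodic by Lemma~\ref{lem:frag}. It contains $Z^c$ and $z$, so it is $\Zh$. Then almost all gaps lie in $Z\cap(z+H)$. As $q\nmid h$, this contradicts the maximality of $h$.

\emph{Case 2. $X\subseteq D\cup R_A$.}
Let $A^*=A\setminus R_A$ and $\tilde Y=Y+h\Zh$. For a gap $c\equiv z\pmod{hq}$, the sets $A^*$ and $c-B$ are disjoint subsets of $z-(\tilde Y\cap(Y+H))$. By \eqref{eq:z} and \eqref{eq:YH},
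\begin{equation}\label{eq:Astar}
\mu(A^*)\le m(\tilde Y\cap(Y+H))-\beta<1/q-\eta,\qquad\text{where }\eta=m((Y+H)\setminus\tilde Y).
\end{equation}

Suppose first that $r\ge2$. We have $\mu(A^*)=\alpha-m(R_A)=m(\tilde Y)-\beta-(1-\gamma)$. For each representation $Z=x+y$ modulo $h$, the set $B$ misses measure at least $1-\gamma$ of the class $y$. So $m(\tilde Y)-\beta\ge2(1-\gamma)$, that is, $\mu(A^*)\ge1-\gamma$. The first inequality in \eqref{eq:Astar} says that $1-\gamma\ge m(\tilde Y\setminus(Y+H))$. As $Y+H$ is not $h$-periodic, translation by $h$ moves one of its classes modulo $q$ outside it. The set $\tilde Y$ has measure at least $1/q-\eta$ in that class, hence also in its translate. Altogether $\mu(A^*)\ge1/q-\eta$, contradicting \eqref{eq:Astar}.

So $h=1$, and \eqref{eq:Astar} gives $\alpha<1/q$. Choose $x\in X$ with $z\in x+Y$, and let $E=A\cup(x+H)$. By inclusion and exclusion, $\partial(E)+\partial(A\cap(x+H))\le\beta+\kappa$. So $\partial(E)\le\kappa$ by \eqref{eq:min}. Apply Lemma~\ref{lem:tau} with $t=1$. It gives $\tau<1$ and $m(\overline E+Y)\le\kappa+e$, where
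\[
e=\frac{E(1)-E(\tau)}{1-\tau}\le\min\{m(\overline E),\ \alpha+1/q\}<\frac2q .
\]
Since $\kappa+2/q=(|Y_{(q)}|+1)/q\le1$, we have $\overline E+Y\ne\Zh$. By Lemma~\ref{lem:frag}, $m(\overline E)=e<2/q$ and $\overline E$ has a period at most $q$. Hence $\overline E$ is a single residue class, and it equals $x+H$. So $|X_{(q)}|=1$ and $\lambda_1(X)=0$. Our initial choice then gives $\kappa=0$, so $|Y_{(q)}|=1$. The pair reduces modulo $q$, a contradiction.
\end{proof}

Define
\[
\Phi(t)=C(t)-A(t)-\beta t,\qquad \Psi(t)=C(t)-B(t)-\alpha t .
\]
Both vanish at $0$ and $1$. Let $\cT$, $\cT_A$, $\cT_B\subseteq[0,1]$ be the supports of the measures with densities $1-\dot C$, $\dot A-m(R_A)$ and $\dot B-m(R_B)$. By \eqref{eq:z}, $1\in\cT$. Any element of $A\setminus R_A$ and any later gap in $Z$ satisfy the hypothesis of Corollary~\ref{cor:local}, and $A\setminus R_A$ has an element at time $0$. So Proposition~\ref{prop:unobstructed} gives
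\begin{equation}\label{eq:Phi}
\Phi\ge0\text{ on }\cT,\qquad\Phi\le0\text{ on }\cT_A,\qquad\text{and hence}\qquad\dot C=\dot A+\beta\text{ a.e.\ on }\cT\cap\cT_A .
\end{equation}
The corresponding statements hold for $\Psi$ and $\cT_B$.

\section{Mixed times}\label{sec:mixed}

Call a time $t$ \emph{mixed} if $\dot A(t)>m(R_A)$, $\dot B(t)>m(R_B)$ and $\dot C(t)<1$. We show that (d) holds if the mixed times have positive measure. First we exclude a borderline periodic situation.

\subsection{Eliminating borderline moduli}

\begin{Lemma}\label{lem:borderline}
There is no multiple $q\ge2$ of $h$ with $|X_{(q)}|\le q\alpha+1$ and $|Y_{(q)}|\le q\beta+1$.
\end{Lemma}

\begin{proof}
Suppose $q$ is such a modulus. For a class $x\in X_{(q)}$ define the deficit $\delta^A_x(t)=t-q\,(A\cap x)(t)$. Define $\delta^B_y$ for $y\in Y_{(q)}$ and $\delta^C_w$ for $w\in X_{(q)}+Y_{(q)}$ in the same way. Then
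\begin{equation}\label{eq:def1}
\sum_x\delta^A_x(t)\le(|X_{(q)}|-q\alpha)t\le t,\qquad\sum_y\delta^B_y(t)\le(|Y_{(q)}|-q\beta)t\le t .
\end{equation}
Since $A$ is disjoint from $c-B$ for every gap $c$,
\begin{equation}\label{eq:def2}
\delta^A_x(t)+\delta^B_y(t)\ge t\qquad\text{if the class $x+y$ has a gap at time $t$.}
\end{equation}

\emph{Step 1. Both hypotheses are equalities.} Suppose that $|X_{(q)}|<q\alpha+1$. Since $\lambda_h(X)=\alpha$, the least period of $X+q\Zh$ divides $h$. So every class of $Y_{(q)}$ inside $Z-X$ gives a representation of $z$ modulo $q$. By \eqref{eq:z}, \eqref{eq:def1} and \eqref{eq:def2} there is only one representation. So $r=1$, $h=1$ and $|Y_{(q)}|=1$, contradicting $\lambda_1(Y)=\beta>0$. The same argument applies to $Y$. In particular $\sum_x\delta^A_x(1)=\sum_y\delta^B_y(1)=1$.

\emph{Step 2. Exact pairs.} Call $(x,y)$ \emph{exact} if the times with $\delta^A_x(t)+\delta^B_y(t)=t$ and $\dot\delta^C_{x+y}(t)>0$ have positive measure. We claim that then
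\begin{equation}\label{eq:exact}
m(X\cap x)+m(Y\cap y)\le1/q .
\end{equation}
Let $G$ be the set of points $g=(t,k)$ with $\pi(k)\in x+y$, $f_C(g)<1$ and $\delta^A_x(t)+\delta^B_y(t)=t$. It has positive measure. Choose $u$ such that $G$ has positive measure both before and after time $u$.

For almost every $g=(t,k)\in G$, consider $f_A$ and $f_B(g-\cdot)$ on $[0,t]\times\pi^{-1}(x)$. Their product vanishes by (M3), and their integrals add up to $t/q$, the measure of this set. So they are indicator functions of complementary sets. Use the points $g$ after time $u$, and apply Lemma~\ref{lem:standard}(ii). Before time $u$, the function $f_A$ over $x$ and the function $f_B$ over $y$ are then indicator functions of periodic sets $P\subseteq x$ and $Q\subseteq y$.

The points of $G$ before time $u$ show that $m(P)+m(Q)=1/q$. They also show, by (M2), that some point $w$ of the class $x+y$ lies outside $(X+Q)\cup(P+Y)$. So $X\cap x$ misses $w-Q$ and $Y\cap y$ misses $w-P$. This proves \eqref{eq:exact}.

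Two exact pairs $(x,y)$, $(x',y')$ with $x\ne x'$ and $y\ne y'$ would give $m(X)+m(Y)\le(|X_{(q)}|+|Y_{(q)}|-2)/q=\gamma$, contrary to \eqref{eq:standing}. So \emph{there are no two disjoint exact pairs.}

\emph{Step 3. Counting deficits.} If $\delta^C_w(1)>0$, then $w\subseteq Z$. Also $w$ has only one representation, since by \eqref{eq:def1} and \eqref{eq:def2} two representations would be disjoint exact pairs. Form a bipartite graph by joining $x\in X_{(q)}$ to $y\in Y_{(q)}$ when $x+y$ lies in $Z$ and has only one representation. Let
\[
n=\sum_w\delta^C_w(1)=|X_{(q)}+Y_{(q)}|-q\gamma>0 .
\]

Suppose $x$ has degree $\deg x\ge1$. The set $(X_{(q)}\setminus\{x\})+Y_{(q)}$ misses $\deg x$ classes of $X_{(q)}+Y_{(q)}$ inside $Z$. It meets $Z$, because either $r\ge2$, or $h=1$ and $|X_{(q)}|\ge2$. So it is not $h$-periodic, and by Lemma~\ref{lem:frag} it has at least $|X_{(q)}|-1+q\beta=q\gamma$ classes. Hence $\deg x\le n$.

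Since $C$ contains translates of $A$ by elements of $B$ at time $0$, we have $\dot\delta^C_{x+y}\le\dot\delta^A_x$. Therefore
\[
n=\sum_{\text{edges }(x,y)}\delta^C_{x+y}(1)\le\sum_x(\deg x)\,\delta^A_x(1)\le n ,
\]
and the same holds for $B$. So along each edge the functions $\delta^A_x$, $\delta^B_y$, $\delta^C_{x+y}$ coincide, and each vertex with non-zero deficit has degree $n$.

\emph{Step 4. Conclusion.} Let $\phi\ne0$ be the common deficit along an edge. By \eqref{eq:def2}, $\dot\phi=0$ almost everywhere on $\{\phi(t)<t/2\}$. So if $\phi(t_0)<t_0/2$, then $\phi$ is constant on $[t_0,1]$. Hence $\phi(t)\ge t/2$ for all small $t$. By \eqref{eq:def1}, each side of the graph has at most two vertices with non-zero deficit.

If one side has two, then so does the other, because the deficits at time $1$ sum to $1$ on each side. These four vertices span two disjoint edges, along which $\phi(t)=t/2$ for small $t$. Both edges are exact, contrary to Step 2. So each side has exactly one vertex with non-zero deficit, and $n=1$. Then $|X_{(q)}+Y_{(q)}|=q\gamma+1=|X_{(q)}|+|Y_{(q)}|-1$, and the pair reduces modulo $q$. This is a contradiction.
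\end{proof}

\subsection{Finding the frequency}

\begin{Proposition}\label{prop:mixed}
If the mixed times have positive measure, then (d) holds.
\end{Proposition}

\begin{proof}
Choose a typical mixed time $t$, and put $f=f_A(t,\cdot)$ and $F=f_C(t,\cdot)$. By \eqref{eq:Phi}, (M2) and (M4),
\begin{equation}\label{eq:fibre}
\int F=\int f+\beta,\qquad F(\cdot+k)\ge f\ \ (k\in B^0),\qquad F(\cdot+k)=1\text{ on }\{f>0\}\ \ (k\in B^+).
\end{equation}
(The last two relations hold first for countable dense sets of $k$, and then for all $k$ by continuity of translation.) The same statements hold with $A$ and $B$ exchanged, for the same $F$. Also $F=1$ outside $Z$, and $\int F<1$.

\emph{Step 1. No periodic $S\supseteq\{f>0\}$ has $F=1$ on $S+Y$.} Suppose $S$ is such a set. Since $t$ is mixed, $S\not\subseteq R_A$. So $S+Y$ meets $Z$ without containing it, and Lemma~\ref{lem:frag} gives $m(S+Y)\ge m(S)+\beta\ge\int F$. Hence $F=1_{S+Y}$ and $m(S+Y)=m(S)+\beta$. The least period $q\ge2$ of $F$ is a multiple of $h$, and \eqref{eq:kn} gives $|Y_{(q)}|\le q\beta+1$.

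Conversely, if $F$ is the indicator function of a $q$-periodic set, then by \eqref{eq:fibre} the classes modulo $q$ on which $f\neq0$ form such a set $S$. The same is true with $A$ and $B$ exchanged, so $|X_{(q)}|\le q\alpha+1$ as well. This contradicts Lemma~\ref{lem:borderline}.

In particular $F$ is not the indicator function of a periodic set. Let $\Sigma\subseteq Z$ be the set of points of $\Zh$ that have no neighbourhood over which $F$ is almost everywhere $0$ or almost everywhere $1$. By compactness $\Sigma\ne\emptyset$. Let $V$ be the closed subgroup generated by $\Sigma-\Sigma$.

\emph{Step 2. We have}
\begin{equation}\label{eq:V}
m(Y+V)\le\beta+m(V).
\end{equation}
\emph{If $V=\Zh$, there is a surjective character $\chi$ of $K$ such that $\chi(B^0)$ lies in a closed arc of length $\beta$ and $F$ is the indicator function of the preimage of a proper arc.}

Apply Lemma~\ref{lem:standard}(i) to $\{f>0\}$ and $B^+$, obtaining $E'$ and $B'$. By \eqref{eq:fibre} and Fubini's theorem, $F=1$ almost everywhere on $P=E'+B'$.

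Suppose first that $m(P)<m(E')+m(B')$. Then the stabilizer $H$ of $P$ is open and proper. Put $S=E'+H$, $\eta=m(S)-\int f\ge0$ and $\eta'=m(B'+H)-\beta\ge0$. By Theorem~\ref{thm:compact}(i),
\[
\int_{K\setminus P}F=m(H)-\eta-\eta' .
\]
Call $k\in B^0$ \emph{exceptional} if $S+k\not\subseteq P$. Such $k$ exist by Step 1. For each of them, pick a coset $x+H\subseteq S$ with $x+k\notin P$. Then
\[
\int_{x+k+H}F\ge\int_{x+H}f\ge m(H)-\eta .
\]
So $\eta'=0$, $F$ vanishes outside $P\cup(x+k+H)$, $f=1$ on $S\setminus(x+H)$, and $F(\cdot+k)=f$ on $x+H$. As $\Sigma\ne\emptyset$, the cosets $x+k+H$ and $x+H$ do not depend on $k$, and $V\subseteq\pi(H)\ne\Zh$. For exceptional $k,k'$ it follows that $\pi(k-k')$ stabilizes $\Sigma$, and so lies in $V$. The other points of $B^0$ lie in $\{k:S+k\subseteq P\}$, an $H$-invariant set of measure at most $\beta$ by \eqref{eq:kn}. This proves \eqref{eq:V}.

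Now suppose that $m(P)\ge m(E')+m(B')$. Then \eqref{eq:fibre} forces $f=1_{E'}$, $F=1_P$ and $m(B')=\beta$. Let $B''$ be the union of $B'$ and a countable dense subset of $B^0$. By \eqref{eq:fibre}, $m(E'+B'')=m(E')+m(B'')$. Apply Theorem~\ref{thm:compact}(ii), and apply it again to $(U_0,V_0)$, translated into $H$, as long as (QP) holds and $m(V_0)>0$. We always have $m(U_0)>0$, by the choice of $E'$. Case (P) never occurs, because $\Sigma\ne\emptyset$.

After $j$ occurrences of (QP) we have an open subgroup $H_j$ of index at least $2^j$, and the parts $E_j\subseteq E'$, $B_j\subseteq B''$ lying in two of its cosets. The set $B''\setminus B_j$ is contained in an $H_j$-invariant set of measure at most $\beta$. On the coset containing $E_j+B_j$ we have $F=1_{E_j+B_j}$, and on every other coset $F$ is $0$ or $1$. So $V\subseteq\pi(H_j)$, and $m(Y+V)\le\beta+2^{-j}$.

If the process never stops, \eqref{eq:V} follows. If it stops, it suffices to show that $\pi(B_j)$ lies in one coset of $V$. If $m(B_j)=0$, the translates $E_j+b$ with $b\in B_j$ all agree almost everywhere, so $\pi(B_j-B_j)$ stabilizes $\Sigma$ and lies in $V$. If (K) holds with the subgroup $H$, then $\Sigma$ is a whole coset of $\pi(H)$, because $\chi$ maps every open subgroup of $H$ onto $\T$. So $V=\pi(H)$. This proves \eqref{eq:V}. We can have $V=\Zh$ only if (K) holds at the first step with $H=K$, and this gives the second claim.

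\emph{Step 3. Conclusion.} The group $V$ depends only on $F$, so also $m(X+V)\le\alpha+m(V)$. By \eqref{eq:standing}, $m(V)>0$. So $V=q\Zh$ with $h\mid q$, and Lemma~\ref{lem:borderline} gives $q=1$. Step 2 now provides one character for $A$ and one for $B$. The kernel of each is the stabilizer of $F$, so they agree up to sign. Property (M5) gives (d).
\end{proof}

\section{Completing the proof}\label{sec:finish}

Theorem~\ref{thm:step} follows from Lemma~\ref{lem:zero}, Proposition~\ref{prop:mixed} and the next result.

\begin{Proposition}
If the mixed times have measure zero, then (e) holds.
\end{Proposition}

\begin{proof}
If $c\in\cT$, and if $a$ is the time of an element of $A$, then for almost every $u\ge0$ for which the terms are defined,
\begin{equation}\label{eq:two}
\dot A(c-u)+\dot B(u)\le1,\qquad\dot C(a+u)\ge\dot B(u).
\end{equation}
Let $\mathcal F=\{t:\dot C(t)=1\}$.

\emph{Step 1. We have $h=1$.} For $c\in\cT$ and $c'<c$, \eqref{eq:two} gives $A(c)-A(c')\le(1-\beta)(c-c')$. So the integral of $\dot\Phi$ over each component of $(0,1)\setminus\cT$ is non-negative, and $\dot\Phi\ge0$ almost everywhere on $\mathcal F\cap\cT$. Hence $\int_{\mathcal F}\dot\Phi\ge0$, and likewise for $\Psi$. It follows that
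\[
\int_{[0,1]\setminus\mathcal F}(2\dot C-\dot A-\dot B-\gamma)\le0 .
\]
Suppose that $r\ge2$, and let $t\notin\mathcal F$ be typical. It is not mixed, so we may assume that $\dot A(t)=m(R_A)$. Write $\dot C(t)=1-1/h+g$ with $0\le g<1/h$. The set $B\setminus R_B$ lies in $r$ classes modulo $h$, and each is translated into $Z$ by an element of $A$ at time $0$. So $\dot B(t)\le m(R_B)+rg$. By \eqref{eq:r},
\[
2\dot C(t)-\dot A(t)-\dot B(t)\ge1+(r-2)(1/h-g)>\gamma .
\]
As $[0,1]\setminus\mathcal F$ has positive measure, this is a contradiction. So $h=1$ and $R_A=R_B=\emptyset$.

\emph{Step 2. An interval without gaps.} Let $(c',c)$ be a component of $(0,1)\setminus\cT$ with $A(c)>A(c')$. Put
\[
a=\min(\cT_A\cap[c',c]),\qquad a'=\min\big((\cT_A\cap[c,1])\cup\{1\}\big).
\]
Then $a<c$. Since $\dot\Phi=1-\beta>0$ on $(c',a)$, \eqref{eq:Phi} gives $\Phi(a)\ge0\ge\Phi(a')$. By \eqref{eq:two}, $\dot C-\dot A$ is at least $\dot B(c-t)$ on $(a,c)$ and at least $\dot B(t-a)$ on $(c,a')$. So
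\[
0\ge\Phi(a')-\Phi(a)\ge B(a'-a)-\beta(a'-a)\ge0 .
\]
Equality holds throughout, which means that
\begin{equation}\label{eq:block}
\dot A(t)+\dot B(c-t)=1\text{ on }(a,c),\qquad\dot C(t)=\dot B(t-a)\text{ on }(c,a'),\qquad B(a'-a)=\beta(a'-a).
\end{equation}
The set $\cT$ contains $c$ and has no isolated points. So $c+v\in\cT$ for arbitrarily small $v>0$. For these $v$, \eqref{eq:two} and \eqref{eq:block} give $\dot B(u+v)\le\dot B(u)$ for almost every $u\in(0,c-a)$. Hence, up to a null set, $\dot B$ \emph{is non-increasing on $(0,c-a)$.}

\emph{Step 3. $\dot B>0$ almost everywhere near $0$.} First, $\dot A$ does not vanish almost everywhere on $\mathcal F$. If it did, then $\dot A\dot B=0$ almost everywhere on $[0,1]$, since almost no time is mixed. The function $\dot C-\dot A-\dot B$ would be non-negative, and by \eqref{eq:Phi} it would equal $\beta$ where $\dot A>0$. But its integral is zero.

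If $A$ has positive measure in a component of $(0,1)\setminus\cT$, the claim follows from Step 2 and $B(u)\ge\beta u$. Otherwise $\mathcal S=\mathcal F\cap\cT\cap\cT_A$ has positive measure, and $\dot A=1-\beta$ almost everywhere on $\mathcal S$ by \eqref{eq:Phi}. For small $u$ the set $\mathcal S\cap(\mathcal S+u)$ has positive measure. So \eqref{eq:two} and Fubini's theorem give $\dot B(u)\le\beta$ for almost every small $u$. As $B(u)\ge\beta u$, we get $\dot B=\beta$ near $0$.

\emph{Step 4. Conclusion.} By symmetry $\dot A>0$ near $0$ too. Almost no time is mixed, so $\dot C=1$ near $0$, and $(0,1)\setminus\cT$ has a component $(0,c)$. Step 2 applies to it with $a=0$. It also applies with $A$ and $B$ exchanged, giving a time $b'$ in place of $a'$. We may assume that $\ell:=a'\le b'$.

Since $\dot B=0$ on $(c,b')$, we have $\beta b'\le B(b')=B(\ell)=\beta\ell$. So $b'=\ell$. Now \eqref{eq:block} and its counterpart give
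\[
A(c)=\alpha\ell,\qquad B(c)=\beta\ell,\qquad c=A(c)+B(c)=\gamma\ell,\qquad\dot C=0\text{ on }(\gamma\ell,\ell).
\]
As $\dot B\le1$ is non-increasing on $(0,c)$, it is positive on $(0,\beta\ell)$. By \eqref{eq:two}, an element of $A$ at a time $a\in(\alpha\ell,\ell)$ would make $\dot C$ positive on the non-empty interval $(a,a+\beta\ell)\cap(\gamma\ell,\ell)$. So there is no such element. The same argument applies to $B$, and (e) holds.
\end{proof}

\section{Relevant examples}

Any finite pair as in Definition~\ref{def:red}(i) can be combined with any core: place the core in the classes $x$ and $y$, and include the other classes completely. Circle and null pairs are discussed in \cite{AR26}. The examples below illustrate the remaining cases.

\begin{Example}[Interval cores]
Let $\alpha,\beta>0$, $\alpha+\beta<1$ and $L_j/L_{j+1}\to0$. The sets
\[
A^\circ=\N_0\cap\bigcup_j(L_{j-1},\alpha L_j],\qquad B^\circ=\N_0\cap\bigcup_j(L_{j-1},\beta L_j]
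\]
have lower densities $\alpha$ and $\beta$ and form an interval pair. An example of this kind appears in \cite[Section 16.2]{AR26}. Now put $A=5A^\circ\cup(5\N_0+1)$ and $B=5B^\circ\cup(5\N_0+1)$. Then $\ld(A+B)=\ld(A)+\ld(B)=(2+\alpha+\beta)/5$. Neither set has a density, and neither meets every residue class.
\end{Example}

\begin{Example}[Infinitely many reductions]
Let $A=B$ consist of $0$ and the integers whose last non-zero digit in base $4$ is $1$. Then $d(A)=1/3$ and $d(A+A)=2/3$. The pair is its own core modulo $4$, with $x=y=0$, so it falls under case (3) of Theorem~\ref{thm:main}. Compare the $7$-adic example in \cite{Gri14}.
\end{Example}

\begin{Example}[The congruence condition]
Let $A=B=2\N_0$, $a=0$ and $c$ odd. Then $A+B=A$ and $\lambda_1(B)=0$. So $\lambda_h(B)$ cannot be replaced by $\ld(B)$ in Theorem~\ref{thm:local}.
\end{Example}

\section{Further explorations}

Kneser proved his theorem for any number of summands, and with the sum of the lower densities replaced by a joint lower density, which can be larger. Our proof uses a lower bound for each counting function separately.

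\begin{Question}
Which sets $A_1,\dots,A_k\subseteq\N_0$ satisfy
\[
\ld(A_1+\dots+A_k)=\liminf_{n\to\infty}\frac1n\sum_{i=1}^k|A_i\cap[0,n]|\ ?
\]
\end{Question}

The proof of Theorem~\ref{thm:stable} is by compactness and gives no bounds.

\begin{Question}
Can one take $\delta$ proportional to $\eps$ in Theorem~\ref{thm:stable}?
\end{Question}

\end{document}
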